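# SPECTRAL GAP FOR HARD SPHERE COLLISIONS ON AN ARBITRARY GRAPH

Claude

*Autonomous unpublished manuscript*

We determine, up to universal constant factors, the spectral gap of Kac's three-dimensional hard sphere process when collisions occur along the edges of an arbitrary weighted graph. It is of order $\rho^{1/2}\lambda$, where $\rho$ is the energy per particle and $\lambda$ is the spectral gap of the random walk on the graph.

## 1. Introduction.

1.1. *Basic definitions.* Let $V$ be a set of $n\ge2$ vertices, and give each pair $e=\{x,y\}$ a weight $c_e\ge0$. Assume that the pairs of positive weight form a connected graph. The spectral gap of the random walk is the largest $\lambda$ such that

$$\lambda\sum_x(g_x-\bar g)^2\le\sum_{e=\{x,y\}}c_e(g_x-g_y)^2\tag{1}$$

for all $g\in\mathbf R^V$, where $\bar g$ is the average of $g$.

A *configuration* assigns a velocity $v_x\in\mathbf R^3$ to each vertex, subject to $\sum_xv_x=0$ and $\sum_x|v_x|^2=\rho n$. The configurations form a sphere $\Omega$, and $\mu$ denotes the uniform probability measure on it. For a pair $e=\{x,y\}$, oriented arbitrarily, put $w_e=(v_x-v_y)/\sqrt2$. A *collision* at $e$ gives $w_e$ a uniformly random direction. It preserves $|w_e|$, the sum $v_x+v_y$ and all other velocities.

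In the *collision process with exponent* $\gamma\ge0$, the pair $e$ collides at rate $c_e|w_e|^\gamma$. The case $\gamma=1$ is the collision law of hard spheres, and $\gamma=0$ is the Maxwellian case.

Let $E_e$ be conditional expectation given the velocities outside $e$. The process is reversible for $\mu$, with Dirichlet form

$$\mathcal D(f)=\sum_ec_e\mathcal D_e(f),\qquad \mathcal D_e(f)=\mu\big[|w_e|^\gamma(f-E_ef)^2\big].$$

Its *spectral gap* is $\mathrm{gap}=\inf\mathcal D(f)/\operatorname{Var}(f)$, where the infimum is over nonconstant $f\in L^2(\mu)$.

1.2. *Background and summary of results.* Kac [12] introduced collision processes on the complete graph, with $c_e=1/n$, and asked whether the gap stays bounded away from zero. For constant rates this was proved by Janvresse [11] for scalar velocities, and by Carlen, Carvalho and Loss [5] in three dimensions; see also [2, 7]. Hard spheres are more difficult, because their collision rate vanishes when two velocities agree. That case was settled in [6].

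Two lines of work go beyond the complete graph. On lattices, Sasada proved diffusive bounds for binary collisions with nondegenerate rates [16], and for degenerate rates when energy is the only conserved quantity [17]; see also [8]. On arbitrary graphs, following the proof of Aldous' conjecture [3], the gap has been compared with $\lambda$ for zero range processes [10] and for energy exchange models with constant rates [4, 13].

These methods do not cover hard spheres. The arguments of [4, 13] use the invariance of spaces of polynomials, which fails for $\gamma>0$. As noted in [13], the recursion used on the complete graph has no sharp counterpart on general graphs. Conservation of momentum adds a further obstacle: a slowly varying velocity field can carry all the energy while every collision rate is small. We know of no earlier bound of the correct order for $\gamma=1$ even on the cycle.

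We prove (Theorem 7) that for $0\le\gamma<2$ and every weighted graph,

$$C^{-1}\rho^{\gamma/2}\lambda\le\mathrm{gap}\le C\rho^{\gamma/2}\lambda,\tag{2}$$

where $C$ depends only on $\gamma$. For example, hard spheres on $\mathbf Z^d/L\mathbf Z^d$ with unit weights have relaxation time of order $\rho^{-1/2}L^2$. Along the way we show (Theorem 2) that for constant rates, and any conserved quantities, a uniform gap on the complete graph gives a gap of order at least $\lambda$ on every graph.

Some restriction on $\gamma$ is necessary, in contrast with [17]. Take the path with unit weights and $\rho=1$, and let $A$ be the event that $|w_e|<4/n$ on every edge. This set is open and contains a linear velocity profile, so $0<\mu(A)\le1/2$ for large $n$. Testing with $\mathbf 1_A$ gives $\mathrm{gap}\le2n(4/n)^\gamma$. Thus (2) fails for $\gamma>3$. We do not settle the range $2\le\gamma\le3$.

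## 2. Comparison with the complete graph.

Suppose that the permutations of $V$ act on a $\sigma$-finite measure space and preserve the measure. Write $\tau_e$ for the transposition of the pair $e$, and $\Pi$ for the operator that averages over all permutations. The next theorem is the result of Caputo, Liggett and Richthammer on the interchange process, applied to the function $\sigma\mapsto f(\sigma v)$ and integrated over $v$.

THEOREM 1 ([3]). *For every $f\in L^2$,*
$$\|f-\Pi f\|^2\le\frac1{2\lambda}\sum_ec_e\|f-f\circ\tau_e\|^2.$$

Now let the measure be a probability measure. A *collision system* is a family of orthogonal projections $E_e$ on $L^2$, one for each pair, with three properties:

- Each $E_e$ fixes the constants, and $(E_ef)\circ\tau_e=E_ef$.
- Projections belonging to disjoint pairs commute.
- Conjugation by a permutation of $V$ permutes the $E_e$ as it permutes the pairs.

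The conditional expectations of Section 1.1 form a collision system. So do the two-site conditional expectations of i.i.d. variables conditioned on any additive conserved quantities, as in [2]. Suppose that $\Delta>0$ satisfies

$$\Delta\operatorname{Var}(f)\le\frac1n\sum_e\|f-E_ef\|^2\qquad\text{for all }f,\tag{3}$$

where the sum is over all pairs.

THEOREM 2. *For every collision system satisfying* (3) *and every weighted graph,*
$$\operatorname{Var}(f)\le\frac{36(1+12/\Delta)}{\lambda}\sum_ec_e\|f-E_ef\|^2.$$

The proof uses two lemmas. A *full matching* is a set of $\lfloor n/2\rfloor$ disjoint pairs, which need not have positive weight.

LEMMA 3. *Assign a number $a_e\ge0$ to every pair, and let $a=\sum_ec_ea_e$.*

(a) *There is a spanning tree whose edges satisfy $\sum a_e\le2a/\lambda$.*

(b) *Suppose that $a_{xz}\le K(a_{xy}+a_{yz})$ for all distinct $x,y,z$, where $K\ge1$. Then some full matching $M$ satisfies $\sum_{b\in M}a_b\le2Ka/\lambda$.*

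PROOF. Choose a spanning tree with probability proportional to the product of its weights. By Kirchhoff's formula [14, Chapter 4], it contains $e$ with probability $c_eR_e$, where $R_e$ is the effective resistance between the endpoints of $e$. Since $(g_x-g_y)^2\le2\sum_z(g_z-\bar g)^2$, inequality (1) gives $R_e\le2/\lambda$. Taking expectations proves (a).

For (b), root the tree from (a) and take a deepest leaf. If it has a sibling, match it with that sibling, which is also a leaf. Otherwise match it with its parent. Delete the two matched vertices, and repeat until at most one vertex remains. The matched pairs are joined in the tree by edge-disjoint paths of length at most two. $\square$

For a set $M$ of disjoint pairs, let $E_M=\prod_{b\in M}E_b$. The next lemma is a version, for symmetric functions, of the detectability lemma of [1].

LEMMA 4. *Assume* (3). *If $n\ge4$ and $M$ is a full matching, then*
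$$\operatorname{Var}(f)\le(3+36/\Delta)\big(\|f-\Pi f\|^2+\|f-E_Mf\|^2\big).$$

PROOF. Put $h=\Pi f$ and $k=|M|\ge2$. For $0\le j<k$, let
$$d_j=\|(1-E_e)E_Jh\|^2=\|E_Jh\|^2-\|E_eE_Jh\|^2,$$
where $J$ consists of $j$ disjoint pairs and $e$ is disjoint from them. Since $h$ is symmetric, $d_j$ does not depend on the choice of $J$ and $e$. Inserting one more commuting projection cannot increase a norm, so $d_j$ is nonincreasing. The $d_j$ sum to $\|h-E_Mh\|^2$, and therefore
$$d_{k-2}\le\|h-E_Mh\|^2/(k-1).$$

Given any pair $e$, choose distinct $b,b'\in M$ such that $e$ is disjoint from all pairs in $J=M\setminus\{b,b'\}$. With $h'=E_Jh$ we get
$$\|(1-E_e)E_Mh\|\le\|(1-E_e)h'\|+\|(1-E_b)h'\|+\|(1-E_{b'})h'\|=3\sqrt{d_{k-2}}.$$
Apply (3) to $E_Mh$, and use $(n-1)/2\le2(k-1)$. This gives $\Delta\operatorname{Var}(E_Mh)\le18\|h-E_Mh\|^2$, so
$$\operatorname{Var}(h)\le(1+18/\Delta)\|h-E_Mh\|^2.$$
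The lemma follows, because $\operatorname{Var}(f)=\|f-h\|^2+\operatorname{Var}(h)$ and $\|h-E_Mh\|\le\|f-E_Mf\|+\|f-h\|$. $\square$

PROOF OF THEOREM 2. Let $a_e=\|f-E_ef\|^2$ and $a=\sum_ec_ea_e$. Since $E_ef$ is invariant under $\tau_e$, we have $\|f-f\circ\tau_e\|\le2\sqrt{a_e}$. Hence Theorem 1 gives $\|f-\Pi f\|^2\le2a/\lambda$.

The transposition $\tau_{xy}$ conjugates $E_{yz}$ to $E_{xz}$. It follows that $\sqrt{a_{xz}}\le\sqrt{a_{yz}}+2\sqrt{a_{xy}}$, and so

$$a_{xz}\le5(a_{xy}+a_{yz}).\tag{4}$$

By Lemma 3(b), some full matching satisfies $\|f-E_Mf\|^2\le\sum_{b\in M}a_b\le10a/\lambda$. For $n\ge4$, Lemma 4 finishes the proof. For $n\le3$, Lemma 3(a) and (4) give $\sum_ea_e\le12a/\lambda$, and we apply (3) directly. $\square$

## 3. Collisions with degenerate rates.

We return to the process of Section 1.1. Put $m=\gamma/2$. From now on, $C$ denotes a constant that depends only on $\gamma$ and may change from line to line. We need two known results about the complete graph.

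THEOREM 5 ([5, 7]). *The conditional expectations of Section* 1.1 *satisfy* (3) *with a constant $\Delta>0$ that does not depend on $n\ge2$.*

THEOREM 6 ([17], Section 2). *Let $N\ge2$, and let $\eta$ be uniform on $\{\eta\in\mathbf R_+^N:\sum_i\eta_i=NT\}$. Write $\operatorname{Var}_{ij}$ for the conditional variance given the coordinates other than $i$ and $j$. Then every square-integrable $h$ satisfies*
$$T^m\operatorname{Var}(h)\le\frac CN\sum_{i<j}\mathbf E\big[(\eta_i+\eta_j)^m\operatorname{Var}_{ij}(h)\big].$$

Our main result is the following.

THEOREM 7. *Let $0\le\gamma<2$. Then* (2) *holds for every connected weighted graph and every $\rho>0$.*

When $\gamma>0$, Theorem 1 does not apply directly, since $\mathcal D_e$ gives little control over the exchange of two nearby velocities. We get around this by exchanging only one component of the velocities at a time. We first average over some variables belonging to the other two components, which keeps the relative speeds from being small.

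PROOF. By scaling, we may take $\rho=1$.

*The upper bound.* Choose $g\neq0$ with $\bar g=0$ giving equality in (1). Let $f=\sum_xg_xv_x^1$, where the superscript denotes the first component. Then $\operatorname{Var}(f)\ge\frac13\sum_xg_x^2$ and $f-E_ef=(g_x-g_y)w_e^1/\sqrt2$. Since $\mu[|w_e|^4]\le4$, we get $\mathcal D(f)\le C\lambda\operatorname{Var}(f)$.

*Choice of a matching.* For $\gamma=0$, the lower bound follows from Theorems 2 and 5. So assume $0<m<1$. Fix $f$ with $\mu[f]=0$, and write $\mathcal D_e=\mathcal D_e(f)$ and $\mathcal D=\mathcal D(f)$.

For distinct $x,y,z$, let $E_{xyz}$ be conditional expectation given the other velocities. Let $U_{xyz}$ be the sum of the squared distances of $v_x,v_y,v_z$ from their average. Lemma A.1 in the Appendix states that

$$\mu\big[U_{xyz}^m(f-E_{xyz}f)^2\big]\le C(\mathcal D_{xy}+\mathcal D_{yz}).\tag{5}$$

If $e$ is a pair in the triple, then $|w_e|^2\le U_{xyz}$, and both $U_{xyz}$ and $E_{xyz}f$ are fixed by $E_e$. Hence

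$$\mathcal D_e\le\mu\big[U_{xyz}^m(f-E_ef)^2\big]\le C(\mathcal D_{xy}+\mathcal D_{yz}).\tag{6}$$

Lemma 3(b) now provides a full matching $M$, fixed for the rest of the section, such that

$$\sum_{b\in M}\mathcal D_b\le C\mathcal D/\lambda.\tag{7}$$

*Large $n$.* Let $n\ge4$ and $N=|M|$. For a unit vector $u\in\mathbf R^3$, let $w_e^\perp$ be the projection of $w_e$ on the plane orthogonal to $u$. Define
$$H=\sum_{b\in M}|w_b|^2,\qquad T_u=\frac1N\sum_{b\in M}|w_b^\perp|^2.$$
The permutations of $V$ also act on $\Omega$ by permuting only the components $v_x\cdot u$. This action preserves $\mu$ and $T_u$. Denote its transpositions by $\tau_e^u$ and its averaging operator by $\Pi^u$. Let $\mathbf E_u$ and $\mathbf P_u$ refer to a uniformly random $u$. Lemmas 9, 10 and 11 below give, respectively,

$$\mu\big[T_u^m(f-\Pi^uf)^2\big]\le C\mathcal D/\lambda,\tag{8}$$

$$\mu\big[f^2\,\mathbf 1(H\le n/64)\big]\le C\mathcal D/\lambda+(C/n)\|f\|^2,\tag{9}$$

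$$\|f\|^2\le C\,\mathbf E_u\|f-\Pi^uf\|^2.\tag{10}$$

Fix $\delta\in(0,1/2)$ and a configuration with $H>n/64$. Let $\phi_b$ be the angle between $w_b$ and $u$. Then $NT_u/H$ is an average of the numbers $\sin^2\phi_b$, with weights $|w_b|^2/H$.

If $T_u\le\delta/32$, this average is at most $\delta$, so the pairs with $\sin^2\phi_b\le2\delta$ carry at least half of the weight. Each pair has this property with probability $1-\sqrt{1-2\delta}\le2\delta$. Markov's inequality gives $\mathbf P_u(T_u\le\delta/32)\le4\delta$.

Multiplication by $\mathbf 1(T_u\le\delta/32)$ commutes with $\Pi^u$. Therefore (8) and (9) yield
$$\begin{aligned}\mathbf E_u\|f-\Pi^uf\|^2&\le C\delta^{-m}\mathcal D/\lambda+\mathbf E_u\,\mu\big[f^2\,\mathbf 1(T_u\le\delta/32)\big]\\&\le C\delta^{-m}\mathcal D/\lambda+(4\delta+C/n)\|f\|^2.\end{aligned}$$
Insert this in (10). For suitable $\delta$ and $n_0$, depending only on $\gamma$, we obtain $\|f\|^2\le C\mathcal D/\lambda$ whenever $n\ge n_0$.

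*Small $n$.* For $n=2$ the collision rate is constant, and the claim is immediate. Let $3\le n<n_0$. Using (6) repeatedly along the tree of Lemma 3(a), we get $\mathcal D_e\le C\mathcal D/\lambda$ for every pair $e$.

Since $\sum_z|v_z-v_x|^2\ge n$, every pair $\{x,y\}$ satisfies $\max_zU_{xyz}\ge1/2$ at every configuration. Summing (6) over $z$ therefore gives $\|f-E_{xy}f\|^2\le C\mathcal D/\lambda$. Theorem 5 completes the proof. $\square$

It remains to prove (8), (9) and (10). Fix $u$, and write $T=T_u$ and $M=\{b_1,\dots,b_N\}$. The vector $W=(w_{b_1}^\perp,\dots,w_{b_N}^\perp)$ gives orthonormal coordinates on a $2N$-dimensional subspace of $\{\sum_xv_x=0\}$. Let $Z$ be the projection of $v$ on the orthogonal complement of this subspace, and let $B$ be conditional expectation given $Z$.

The variable $T$ is a function of $Z$. Given $Z$, the vector $W$ is uniform on the sphere $|W|^2=NT$. Thus the energies $\eta_j=|w_{b_j}^\perp|^2$ are uniform on a simplex. The polar angles $\theta_j$ of the vectors $w_{b_j}^\perp$ are uniform, and independent of each other and of the energies.

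The next lemma shows that $f$ is close to $Bf$. Its proof moves a packet of energy through the graph over a frozen background. This device comes from the comparison of zero range processes by means of one extra particle, due to Morris [15] and, in the form that involves $\lambda$, to Hermon and Salez [10]. The weight $s^{m-1}$ on packet sizes is that of the stick process [9].

LEMMA 8. *We have $\mu[T^m(f-Bf)^2]\le C\mathcal D/\lambda$.*

PROOF. *Step* 1: *Packets.* On the space $\{\sum_xv_x=0\}$, write Lebesgue measure as $\int\sigma_r\,dr$, where $\sigma_r$ is a uniform measure on the sphere $|v|^2=r$, depending continuously on $r$. Normalize so that $\sigma_n=\mu$.

For any pair $e$, let $S_e^s$ be the map that stretches $w_e^\perp$ so that $|w_e^\perp|^2$ increases by $s$. It leaves unchanged the polar angle $\theta$ of $w_e^\perp$ and the remaining orthogonal coordinates $z$. In these variables $\sigma_r$ equals $\mathbf 1(|z|^2<r)\,d\theta\,dz$, up to a factor independent of $r$. So $S_e^s$ carries $\sigma_{n-s}$ to the restriction of $\mu$ to $\{|w_e^\perp|^2>s\}$.

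Let $\|\cdot\|_*$ be the $L^2$ norm for the measure $s^{m-1}\,ds\,\sigma_{n-s}(d\zeta)$, with $0<s<n$. For $h\in L^2(\mu)$, let $h\circ S_e$ denote the function $(s,\zeta)\mapsto h(S_e^s\zeta)$. Then

$$\|h\circ S_e\|_*^2=m^{-1}\mu\big[|w_e^\perp|^{2m}h^2\big].\tag{11}$$

Put $F_e=f\circ S_e$. If $e=\{x,y\}$ and $e'=\{y,z\}$, then $S_e^s\zeta$ and $S_{e'}^s\zeta$ agree outside $\{x,y,z\}$. Hence $(E_{xyz}f)\circ S_e=(E_{xyz}f)\circ S_{e'}$. Applying (11) to $h=f-E_{xyz}f$ and using (5), we get

$$\|F_e-F_{e'}\|_*^2\le C(\mathcal D_e+\mathcal D_{e'})\tag{12}$$

whenever $e$ and $e'$ share a vertex.

*Step* 2: *Transport through the graph.* Let $d_x=\sum_{e\ni x}c_e$. Testing (1) on the indicator of $x$ shows that $d_x\ge\lambda/2$. Define
$$F_x=\sum_{e\ni x}\frac{c_e}{d_x}F_e,\qquad\mathcal D_x=\sum_{e\ni x}\frac{c_e}{d_x}\mathcal D_e.$$
Then $\sum_xd_x\mathcal D_x=2\mathcal D$, and so $\sum_x\mathcal D_x\le4\mathcal D/\lambda$. By (12) and convexity, every pair $e\ni x$ satisfies

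$$\|F_e-F_x\|_*^2\le C(\mathcal D_e+\mathcal D_x).\tag{13}$$

It follows that $\sum_{\{x,y\}}c_{xy}\|F_x-F_y\|_*^2\le C\mathcal D$. Inequality (1) holds for functions with values in a Hilbert space, so $\sum_x\|F_x-\bar F\|_*^2\le C\mathcal D/\lambda$. Now apply (13) to each $b_j$ and one of its endpoints, and use (7). The result is

$$\frac1N\sum_{i<j}\|F_{b_i}-F_{b_j}\|_*^2\le\sum_j\|F_{b_j}-\bar F\|_*^2\le C\mathcal D/\lambda.\tag{14}$$

*Step* 3: *The energies.* Fix $i<j$. Condition on $Z$, on all the angles, and on the energies other than $\eta_i$ and $\eta_j$. Then $f$ becomes a function $h(t)$ of $t=\eta_i/(\eta_i+\eta_j)$, which is uniform on $[0,1]$. The substitution $v=S_{b_i}^s\zeta$ gives
$$\|F_{b_i}-F_{b_j}\|_*^2=\mu\Big[(\eta_i+\eta_j)^m\int_0^1\!\!\int_0^t(t-t')^{m-1}\big(h(t)-h(t')\big)^2\,dt'\,dt\Big].$$
Since $m<1$, the double integral is at least the variance of $h$.

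Let $A$ be conditional expectation given $Z$ and the angles, and let $\|\cdot\|_T$ be the norm of $L^2(T^m\mu)$. Theorem 6 and (14) imply

$$\|f-Af\|_T^2\le C\mathcal D/\lambda.\tag{15}$$

*Step* 4: *The angles.* Let $\Theta_j$ average over $\theta_j$, and put $f_j=\Theta_1\cdots\Theta_{j-1}(1-\Theta_j)f$. The projections $A,\Theta_1,\dots,\Theta_N$ commute, and their product is $B$. Hence

$$\|f-Bf\|_T^2=\|f-Af\|_T^2+\sum_j\|Af_j\|_T^2.\tag{16}$$

The function $E_{b_j}f$ does not depend on $\theta_j$, so
$$\mu[\eta_j^mf_j^2]\le\mu[\eta_j^m(f-\Theta_jf)^2]\le\mathcal D_{b_j}.$$
Given $Z$ and the angles, the event $\eta_j\ge T$ has probability $(1-1/N)^{N-1}\ge1/3$. Therefore
$$\tfrac13\|Af_j\|_T^2\le\mu\big[T^m\mathbf 1(\eta_j\ge T)(Af_j)^2\big]\le2\mathcal D_{b_j}+2\|f_j-Af_j\|_T^2.$$
By orthogonality, $\sum_j\|f_j-Af_j\|_T^2\le\|f-Af\|_T^2$. The lemma now follows from (7), (15) and (16). $\square$

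Averaging with $B$ removes the degeneracy on all edges at once, so that Theorem 1 can be used.

LEMMA 9. *Inequality* (8) *holds for every unit vector $u$.*

PROOF. Let $e$ be any pair. At least one of its endpoints is covered by $M$. Hence $w_e^\perp$ is the sum of a function of $Z$ and a combination $\sum_j\beta_jw_{b_j}^\perp$, where $\beta\in\mathbf R^N$ has norm $|\beta|\ge1/2$.

By rotation invariance of $W$, this combination has the same conditional law as $|\beta|w_{b_1}^\perp$. The conditional density of $\eta_1$ is at most $1/T$, so the planar density of $w_{b_1}^\perp$ is at most $1/(\pi T)$. Consequently $\mu(|w_e|\le r\mid Z)\le4r^2/T$. Since $\gamma<2$, integration gives

$$B\big(|w_e|^{-\gamma}\big)\le CT^{-m}.\tag{17}$$

The map $\tau_e^u$ acts only on $Z$ and preserves $T$, so it commutes with $B$. It reflects $w_e$ and fixes the velocities outside $e$, so it preserves both $|w_e|$ and $E_ef$. By the conditional Cauchy–Schwarz inequality and (17),
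$$\|Bf-(Bf)\circ\tau_e^u\|_T^2\le C\mu\big[|w_e|^\gamma(f-f\circ\tau_e^u)^2\big]\le C\mathcal D_e.$$

Apply Theorem 1 to $Bf$ and the invariant measure $T^m\mu$. This gives $\|Bf-\Pi^uBf\|_T^2\le C\mathcal D/\lambda$. Since $1-\Pi^u$ is a contraction for $\|\cdot\|_T$, Lemma 8 yields (8). $\square$

We next treat the slowly varying configurations, on which $H$ is small. Here we blur the velocities with Gaussian noise. The noise makes the exchange of two nearby velocities hard to detect, which compensates for its low rate.

LEMMA 10. *Inequality* (9) *holds.*

PROOF. For $v\in\Omega$, let $k(v,\cdot)$ be the density of $v+\xi/20$, where $\xi$ is a standard Gaussian vector in $(\mathbf R^3)^V$. Define
$$g(y)=\Big(\int f(v)^2k(v,y)\,\mu(dv)\Big)^{1/2},\qquad y\in(\mathbf R^3)^V.$$
Then $\int g^2\,dy=\|f\|^2$.

Fix a pair $e$, and write $f'=f\circ\tau_e$, $g'=g\circ\tau_e$ and $k'(v,y)=k(\tau_ev,y)=k(v,\tau_ey)$. Since $\tau_e$ preserves $\mu$, for each $y$ we have
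$$g^2-g'^2=\tfrac12\mu\big[(f^2-f'^2)(k-k')\big],\qquad g^2+g'^2=\tfrac12\mu\big[(f^2+f'^2)(k+k')\big].$$
The Cauchy–Schwarz inequality gives
$$(g-g')^2\le\frac{(g^2-g'^2)^2}{g^2+g'^2}\le\mu\Big[(f-f')^2\frac{(k-k')^2}{k+k'}\Big].$$
Because $|v-\tau_ev|=2|w_e|$, we also have
$$\int\frac{(k-k')^2}{k+k'}\,dy\le2\int\big(\sqrt k-\sqrt{k'}\big)^2dy=4\big(1-\exp(-200|w_e|^2)\big)\le C|w_e|^\gamma.$$
Thus $\int(g-g')^2\,dy\le C\mathcal D_e$. Theorem 1, applied to Lebesgue measure, shows that

$$\int(g-\Pi g)^2\,dy\le C\mathcal D/\lambda.\tag{18}$$

Extend $H$ to $(\mathbf R^3)^V$ by the same formula. Then $\sqrt H$ is the norm of an orthogonal projection, so it is 1-Lipschitz. Let
$$G=\{y:\operatorname{dist}(y,\Omega)\le\sqrt n/8\ \text{ and }\ H(y)\le n/16\}.$$
By Markov's inequality, $|\xi|/20\le\sqrt n/8$ with probability at least $1/2$. When this happens and $H(v)\le n/64$, the point $v+\xi/20$ lies in $G$. Therefore

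$$\mu\big[f^2\,\mathbf 1(H\le n/64)\big]\le2\int_Gg^2\,dy\le4\int(g-\Pi g)^2\,dy+4\int(\Pi\mathbf 1_G)(\Pi g)^2\,dy.\tag{19}$$

To bound $\Pi\mathbf 1_G(y)$, let $v$ be a point of $\Omega$ nearest to $y$. If a permutation $\sigma$ satisfies $\sigma y\in G$, then $H(\sigma v)\le(3/8)^2n<n/4$. So Proposition A.2 gives $\Pi\mathbf 1_G\le C/n$ everywhere. Combining this with (18) and (19) proves (9). $\square$

LEMMA 11. *Inequality* (10) *holds.*

PROOF. By Lemma 4 and Theorem 5, it suffices to bound $\|f-\Pi f\|^2$ and $\|f-E_Mf\|^2$ by multiples of $\mathbf E_u\|f-\Pi^uf\|^2$.

If $u_1,u_2,u_3$ are orthonormal, the projections $\Pi^{u_i}$ commute, and the range of their product consists of symmetric functions. Hence $\|f-\Pi f\|^2\le\sum_i\|f-\Pi^{u_i}f\|^2$. Averaging over the frame gives
$$\|f-\Pi f\|^2\le3\,\mathbf E_u\|f-\Pi^uf\|^2.$$

For the second bound, write $f-E_Mf$ as the orthogonal sum of the functions $h_j=E_{b_1}\cdots E_{b_{j-1}}(1-E_{b_j})f$. Let $Q^u$ be the orthogonal projection onto the functions invariant under $\tau_b^u$ for all $b\in M$. It commutes with each $E_{b_j}$, and its range contains that of $\Pi^u$. Thus
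$$\|f-\Pi^uf\|^2\ge\|f-Q^uf\|^2\ge\sum_j\|h_j-Q^uh_j\|^2\ge\frac14\sum_j\|h_j-h_j\circ\tau_{b_j}^u\|^2.$$

For a unit vector $\omega$ and uniform $u$, the reflected vector $\omega'=\omega-2(\omega\cdot u)u$ has density $1/|\omega-\omega'|\ge1/2$ with respect to the uniform probability measure on the sphere. Since $E_{b_j}h_j=0$, this gives $\mathbf E_u\|h_j-h_j\circ\tau_{b_j}^u\|^2\ge\|h_j\|^2$. We conclude that $\|f-E_Mf\|^2\le4\,\mathbf E_u\|f-\Pi^uf\|^2$. $\square$

## APPENDIX

We first prove the three-particle estimate needed for Theorem 7 and Lemma 8.

LEMMA A.1. *Inequality* (5) *holds for all distinct $x,y,z$ and all $f\in L^2(\mu)$.*

PROOF. Condition on the other velocities, then translate and rescale. This reduces the claim to the case $n=3$ and $U_{xyz}=3$. We may assume $\mu[f]=0$. Put $e=\{x,y\}$ and $e'=\{y,z\}$. Theorem 5 and (4) give

$$\|f\|^2\le C\big(\|f-E_ef\|^2+\|f-E_{e'}f\|^2\big).\tag{20}$$

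Let $\delta\in(0,1/2)$ and $A=\{|w_e|<\delta\}$. This event is unchanged by collisions at $e$, so
$$\|f-E_ef\|^2\le\delta^{-\gamma}\mathcal D_e+\mu[\mathbf 1_Af^2].$$

The squared lengths of $w_e,w_{e'},w_{xz}$ sum to $9/2$, and $|w_{xz}|\le|w_e|+|w_{e'}|$. Hence $|w_{e'}|\ge1$ on $A$. Given $v_x$, the velocity $v_y$ is uniform on a sphere of radius $|w_{e'}|/\sqrt2$, and $A$ requires it to lie in a given ball of radius $\sqrt2\,\delta$. It follows that $E_{e'}\mathbf 1_A\le4\delta^2$. Therefore
$$\mu[\mathbf 1_Af^2]\le2\mu[\mathbf 1_A(f-E_{e'}f)^2]+2\mu[\mathbf 1_A(E_{e'}f)^2]\le2\mathcal D_{e'}+8\delta^2\|f\|^2.$$
The same bounds hold with $e$ and $e'$ interchanged. Insert them in (20) and take $\delta$ small. $\square$

Lemma 10 relied on the following fact about random matchings.

PROPOSITION A.2. *Let $n\ge4$, and suppose that $\sum_xv_x=0$ and $\sum_x|v_x|^2=n$. If $\sigma$ is a uniform permutation, then $\mathbf P(H(\sigma v)<n/4)\le C/n$.*

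PROOF. List the permuted velocities as $X_1,\dots,X_n$, with $X_{2j-1}$ and $X_{2j}$ on the pair $b_j$. Then $H(\sigma v)=\frac12(n-R)-Y$, where
$$Y=\sum_{j=1}^NX_{2j-1}\cdot X_{2j},$$
and $R$ equals $|X_n|^2$ if $n$ is odd and $0$ otherwise. We have $\mathbf ER\le1$ and $\mathbf E(X_1\cdot X_2)^2\le n/(n-1)\le2$. Moreover,
$$\mathbf E(X_3\cdot X_4\mid X_1,X_2)=\frac{|X_1+X_2|^2-(n-|X_1|^2-|X_2|^2)}{(n-2)(n-3)},$$
which is at most $C/n$ in absolute value. Expanding the square gives $\mathbf EY^2\le Cn$.

By Markov's inequality, $R\le n/4$ and $Y\le n/8$ outside an event of probability $C/n$. These two bounds imply $H(\sigma v)\ge n/4$. $\square$
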